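\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\proof}{\par\noindent{\bf Proof: }}
\newcommand{\QED}{\hfill$\blacksquare$\par\medskip}

\title{Deterministic Truth Revelation in Combinatorial Auctions with General Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Lehmann, O'Callaghan and Shoham gave a deterministic, truthful and computationally feasible auction that approximates the optimal allocation of $k$ goods within $\sqrt{k}$, provided every bidder wants a single bundle. Without that restriction, the best ratio known for a deterministic truthful auction using polynomially many queries is $O(k/\log k)$, and no auction that optimizes over a fixed range of allocations does better. We present a deterministic truthful auction for $n$ bidders with arbitrary monotone valuations whose ratio is $O(k^{6/7}\log^{9/7}(nk))$. It runs in polynomial time when bidders submit lists of exclusive bids or answer demand queries. The auction posts prices. It is arranged so that, in the situations where posted prices break down, the declarations of some bidders spell out a good allocation among other bidders.
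\end{abstract}

\section{Introduction}
\label{sec:intro}
In a combinatorial auction, $k$ goods are sold to $n$ bidders who place values on bundles. The designer wants an allocation of high total value, a feasible computation, and payments that give no bidder a reason to lie. Lehmann, O'Callaghan and Shoham~\cite{LOS} achieved all three for single-minded bidders. They also proved that no payment scheme makes their greedy allocation truthful once a bidder may be interested in two bundles, and they asked for mechanisms that serve larger families of bidders.

Randomized mechanisms have since answered this question. Deterministic mechanisms for general bidders have improved only by a logarithmic factor on the ratio $k$, which one gets by selling all the goods as one lot. We describe a deterministic mechanism with two properties:
\begin{itemize}
\item it is truthful for all monotone valuations, with no verification, no duplicate goods and no prior information about the values, and
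\item with polynomially many demand queries and in polynomial time, it approximates the optimal allocation within $O(k^{6/7}\log^{9/7}(nk))$.
\end{itemize}
To our knowledge it is the first such mechanism with an exponent smaller than $1$.

{\em Note}: We do not reach the ratio $\sqrt{k}$, and our constants are large. Among single-minded bidders the mechanism of~\cite{LOS} remains the better one.

\section{Mechanism design for general bidders}
\label{sec:model}
Let $G$ be the set of goods. The {\em type} of bidder $i\in\{1,\ldots,n\}$ is a monotone function $v_i:2^G\to\mathbb{R}_+$ with $v_i(\emptyset)=0$. His utility is his value for the bundle he receives, less his payment. We write $V_i=v_i(G)$, and $V(I)=\max_{i\in I}V_i$ for a set $I$ of bidders. A mechanism maps each vector $v$ of declared types to disjoint bundles and to payments. The {\em welfare} of an allocation is the sum of the bidders' values. The {\em ratio} of a mechanism is the worst-case quotient of the optimal welfare by the welfare obtained.

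\begin{definition}
A mechanism is {\em truthful} if, whatever the others declare, each bidder maximizes his utility by declaring his own type.
\end{definition}

We use two standard sources of truthfulness. The first is to give a bidder his best entry from a menu of priced bundles that does not depend on his declaration (see, e.g.,~\cite{BGN}). The second is to choose, from a fixed set of outcomes, one that maximizes the declared welfare plus a constant attached to the outcome, and to charge Clarke's payments~\cite{Clarke,Groves}.

A general type is too long to be read in full. A {\em value query} asks for $v_i(S)$. A {\em demand query} puts a price on each good and asks for a bundle of maximal utility. Both are easily answered for a bidder who submits a list of exclusive bids, that is, who values $S$ at the highest of his bids on subsets of $S$.

\section{The limits of known mechanisms}
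\label{sec:known}
Even among single-minded bidders, a ratio of $k^{1/2-\epsilon}$ cannot be attained in polynomial time unless NP = ZPP~\cite{LOS}. With demand queries and randomization, $O(\sqrt{k})$ is attained for general bidders by Lavi and Swamy~\cite{LS}, truthfully in expectation, and by Dobzinski, Nisan and Schapira~\cite{DNS}, truthfully for every outcome of the coins. Good deterministic mechanisms are known when there are at least three copies of each good~\cite{BGN}, or when certain lies can be detected~\cite{KV}. Krysta and Ventre~\cite{KV} point out that the problem is otherwise open even for bidders with two bids.

The best deterministic mechanisms for general bidders have been {\em maximal-in-range}: they optimize exactly over a fixed set of allocations. Holzman et al.~\cite{HKMT} obtained $O(k/\sqrt{\log k})$ in this way. Qiu and Weinberg~\cite{QW} obtained $O(k/\log k)$, which a recent paper~\cite{Qiu} still reports as the best ratio known. They also proved this ratio optimal for maximal-in-range mechanisms with communication polynomial in $k$, and they record the conjecture that such mechanisms are optimal among all deterministic truthful ones. Theorem~\ref{the:main} disproves that conjecture for general bidders.

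Two further lower bounds do not apply here. The $k^{1-\epsilon}$ bound of~\cite{DSS} for arbitrary truthful mechanisms concerns succinctly described types with no access to demand queries. The bounds of~\cite{DRV,Qiu} concern interactive protocols in which honesty must be optimal even against opponents whose strategies correspond to no type. Our notion of truthfulness is that of~\cite{LOS}. When our mechanism is run interactively, honest answers form an ex-post Nash equilibrium, which is the notion used in~\cite{QW}.

\section{Two obstacles to posting prices}
\label{sec:obstacles}
Like~\cite{DNS}, we combine a sale at a uniform price per good with a sale of the whole lot. There, coins choose between the two, and a random sample of bidders sets the price. Without coins we meet two obstacles.

\begin{example}
\label{ex:threshold}
Suppose we post a price, and cancel the sale unless a hundred bidders buy. When about a hundred do, an early bidder may save or sink the sale through the goods he leaves to the others. He may then gain by asking for a bundle that is not his favorite.
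\end{example}

\begin{example}
\label{ex:barely}
Suppose each good costs $1$ and the whole lot costs $100$. Green values the good $a$ at $2$ and the lot at $100.5$. He prefers $a$ if it is available, and the lot otherwise. If Red, who comes before him, buys $a$, then Green demands a lot that can no longer be delivered.
\end{example}

Both obstacles would vanish if we knew one good allocation in advance, since its beneficiaries could simply vote on it. We can compute such an allocation from the declarations of a few bidders, but they could then manipulate it. We therefore let its {\em binary description} govern how other bidders are treated. If either obstacle arises many times in a row, the description can be read from the declarations of those other bidders alone, and a vote becomes safe. Sections~\ref{sec:sale} and~\ref{sec:market} carry this out for the two obstacles, and Section~\ref{sec:main} chooses the price.

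Making bidders agree on a quantity that each computes from the others' bids is an idea from consensus estimates~\cite{GH} and from the derandomization of auctions by hat-guessing games~\cite{AFGHIS}. Those works concern revenue under unlimited supply.

\section{The mass of a set of bidders}
\label{sec:mass}
By adding bidders of value zero, assume that $n$ is a power of two. The {\em nodes} are the interval $\{1,\ldots,n\}$, its two halves, their halves, and so on. They form a binary tree, and $d(z)$ denotes the depth of the node $z$. Let $h=\lceil\log_2(nk+1)\rceil$, so that all depths are less than $h$. For a positive integer $t$, to be chosen later, put
\[
\ell=11t^2h,\qquad \Delta=5th\ell,\qquad \Gamma=30h^2\ell\Delta,\qquad P(z)=2(d(z)+1)\Gamma,
\]
\[
q=4th,\qquad K=2q+2,\qquad N=6Kh^2\Gamma .
\]

Fix a {\em scale} $\theta$, which is a power of two with an integer exponent, and let $p=\theta/t$ be the price of a good. Bidder $i$ is {\em small} if $V_i\le\theta$ and {\em large} otherwise. A large bidder is {\em huge} if $V_i>2\theta$.

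A bundle $S$ is {\em profitable} for $i$ if $v_i(S)>p|S|$. Such a bundle has fewer than $t$ goods if $i$ is small, and fewer than $2t$ if he is not huge. His {\em pick} from a family of bundles is a profitable one maximizing $v_i(S)-p|S|$, or $\emptyset$ if none is profitable. Ties are broken by a fixed rule that depends only on $v_i$ and the family.

Let $v^i$ be the vector obtained from $v$ by giving $i$ the value $2\theta$ for $G$ and $0$ for every other bundle. In $v^i$ he is large but not huge. Nothing computed from $v^i$ depends on his declaration.

\begin{definition}
The {\em mass} of a set $I$ of bidders is
\[
x(I)=x_\theta(I)=|\{i\in I: i\mbox{ is large}\}|+\frac1\theta\max_y\sum_{i,S}y_{i,S}\,(v_i(S)-p|S|).
\]
The sum is over the small bidders of $I$ and all bundles. The weights $y_{i,S}\ge0$ must total at most $1$ for each bidder and for each good.
\end{definition}

\begin{lemma}
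\label{le:mass}
\begin{enumerate}
\item[(a)] Mass is monotone and subadditive, and $x(\{i\})\le1$. Passing from $v$ to $v^i$ decreases no mass, and changes none if $i$ is large.
\item[(b)] If the bidders of $I$ are small and all their profitable bundles meet a set $Y$ of goods, then $x(I)\le|Y|$.
\item[(c)] For disjoint bundles $S_i$, we have $\sum_{i\in I}v_i(S_i)\le p\sum_{i\in I}|S_i|+x(I)\max(\theta,V(I))$.
\item[(d)] $x_\theta(I)\ge x_{2\theta}(I)$. If all of $I$ is small at scale $\theta$, then $x_\theta(I)\ge2x_{2\theta}(I)$.
\item[(e)] Let $f\ge1$ and $m>1$. If at most $f$ nodes $z$ inside a node $u$ have $x(z\cap I)\ge m$, then $x(u\cap I)<2fm$.
\end{enumerate}
\end{lemma}
\proof
Feasible weights stay feasible when restricted to a subset of the bidders, and each coefficient $v_i(S)-p|S|$ is at most $\theta$. This gives (a). It also gives (b), since the bundles meeting $Y$ have total weight at most $|Y|$. For (c), give weight $1$ to the bundles $S_i$ of the small bidders, and bound the value of each large bidder by $V(I)$.

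Halving the scale lowers the price and doubles the factor $1/\theta$. This gives the second claim of (d). The first follows, since a bidder who is large at scale $\theta$ adds $1$ to $x_\theta$ and at most $1$ to $x_{2\theta}$.

For (e), the maximal nodes $z\subseteq u$ with $x(z\cap I)<m$ partition $u$. Each is $u$ itself or a child of one of the $f$ nodes.
\QED

\section{An all-or-nothing sale}
\label{sec:sale}
We now treat Example~\ref{ex:threshold}. We shall define a property of nodes, {\em heaviness}, which holds when the mass is high. We then describe a sale in which nobody can buy unless the node is heavy.

\subsection{Lists}
Let $U$ be a node of small bidders. Let $s$ be its first bidder with $x(U\cap[1,s])\ge P(U)+t$. If there is no such bidder, $U$ has no lists. Otherwise a {\em list} $w$ names $5t$ bidders of $U$ after $s$, and assigns them disjoint non-empty bundles of fewer than $t$ goods each. It is {\em approved} if each bundle is profitable for its bidder. We write $e(w)$ for the last bidder named, and $R(w)$ for the bidders of $U$ after $e(w)$.

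To form the {\em greedy list} $b$, let the bidders after $s$ pick in order from the goods not yet picked, until $5t$ of them have picked something. If $b$ exists it is approved. By Lemma~\ref{le:mass}(b), $w=b$ also satisfies
\begin{equation}
\label{eq:early}
\mbox{the bidders of $(s,e(w)]$ not named by $w$ have mass at most $\Delta$.}
\end{equation}
For any list satisfying~(\ref{eq:early}), since $6t+1\le\Delta$,
\begin{equation}
\label{eq:prefix}
x((s,e(w)])<2\Delta\qquad\mbox{and}\qquad x(U\cap[1,e(w)])<P(U)+2\Delta .
\end{equation}

A list is a set of at most $5t^2$ pairs of a bidder and a good, so it can be written with $5t^2h$ bits. Append the complement of this string, and then zeros. Call the resulting bits $\beta_1(w),\beta_2(w),\ldots$. Because of the complement, if $\beta_r(w')\le\beta_r(w)$ for all $r$, then $w'=w$. For a depth $j$, put
\[
\ell_j=10t^2h+h-j\le\ell,\qquad L_{j,r}(w)=5\Delta\,(2j+1+\beta_r(w))\le10h\Delta .
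\]

\begin{definition}
The list $w$ {\em fits} a set $I\subseteq R(w)$ if, for some $j$, there are distinct nodes $C_1,\ldots,C_{\ell_j}\subseteq U$ of depth $j$, in left-to-right order, with $x(C_r\cap I)\ge L_{j,r}(w)$ for all $r$.
\end{definition}

For $I=R(w)$ and a given $j$, we search for such nodes by always taking the leftmost one that qualifies. The search finds $\ell_j$ nodes whenever that is possible. For each $C_r$ found, the {\em block} $F_r$ is the shortest prefix of $C_r\cap R(w)$ of mass at least $L_{j,r}(w)$. Its mass is less than $L_{j,r}(w)+1$. If the search succeeds, the blocks cut the rest of $R(w)$ into $\ell_j+1$ intervals, possibly empty, called the {\em gaps}.

\begin{definition}
A list is {\em tight} if it satisfies~(\ref{eq:early}) and, at some depth, its search succeeds and all its gaps have mass less than $\Delta$.
\end{definition}

Tightness does not depend on the types of the bidders named by the list.

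\begin{lemma}
\label{le:rigid}
If $w$ is tight and $w'$ fits $R(w')$, then $w'=w$. In particular, at most one list is tight.
\end{lemma}
\proof
Let $w$ be tight at depth $j$, with nodes $C_r$ and blocks $F_r$. Let $J$ be an interval of bidders of $U$ after $s$. By~(\ref{eq:prefix}) and subadditivity,
\begin{equation}
\label{eq:read}
\begin{array}{ll}
x(J)<3\Delta & \mbox{if $J$ meets no block,}\\
x(J)<L_{j,r}(w)+5\Delta & \mbox{if $F_r$ is the only block that $J$ meets.}
\end{array}
\end{equation}
Let $w'$ fit through nodes $C'_r$ of depth $j'$. If $j'>j$, then $C'_1$ meets at most one block. Hence $x(C'_1\cap R(w'))<5\Delta(2j+3)\le L_{j',1}(w')$, a contradiction.

So $j'\le j$, and each block meets only one node of depth $j'$. By~(\ref{eq:read}) each $C'_r$ meets a block, so $\ell_{j'}\le\ell_j$. Therefore $j'=j$ and $C'_r=C_r$ for all $r$. Now~(\ref{eq:read}) gives $L_{j,r}(w')<L_{j,r}(w)+5\Delta$, that is, $\beta_r(w')\le\beta_r(w)$ for all $r$.
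\QED

\subsection{Heavy nodes and groups}
\begin{definition}
A node $U$ of small bidders is {\em heavy} if its greedy list $b$ exists and fits $R(b)$, or if it has an approved tight list. A node $U$ containing a large bidder is {\em heavy} if $x(U)\ge P(U)$.
\end{definition}

Whether a node is heavy depends only on its own bidders.

\begin{lemma}
\label{le:heavy}
\begin{enumerate}
\item[(a)] A heavy node $U$ has $x(U)\ge P(U)$.
\item[(b)] If $x(U)\ge P(U)+\Gamma$, then $U$ is heavy. If moreover its bidders are small, then $b$ exists and fits $R(b)\setminus\{i\}$ for every $i$.
\item[(c)] The parent of a heavy node is heavy.
\item[(d)] A heavy node is also heavy in $v^i$, and at every smaller scale.
\end{enumerate}
\end{lemma}
\proof
Part (a) holds because a node with a list has a bidder $s$.

In (b) we may assume that the bidders are small. The bidder $s$ exists. If the picking for $b$ did not finish, the bidders after $s$ would have mass at most $5t^2+5t$ by Lemma~\ref{le:mass}(a,b), which is too little. So $b$ exists. By~(\ref{eq:prefix}), $I=R(b)\setminus\{i\}$ has mass greater than $\Gamma-2\Delta-1\ge20h^2\ell\Delta$. If $b$ did not fit $I$, fewer than $\ell$ nodes $z\subseteq U$ at each depth would have $x(z\cap I)\ge10h\Delta$. This contradicts Lemma~\ref{le:mass}(e).

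Part (c) follows from (a) and (b), as $P$ drops by $2\Gamma$ from a child to its parent. Part (d) follows from (a), (b) and Lemma~\ref{le:mass}(a,d), since $2P(U)\ge P(U)+\Gamma$.
\QED

A {\em core} is a minimal heavy node. A {\em group} is a maximal node containing exactly one core. Groups are heavy and pairwise disjoint, and the heavy nodes inside a group are those containing its core.

A node is {\em wide} if it contains $K$ disjoint heavy nodes or, equivalently, $K$ groups. A wide node stays wide in $v^i$ and at smaller scales. A node that is not wide contains fewer than $Kh$ heavy nodes, and every node of mass at least $3h\Gamma$ is heavy. By Lemma~\ref{le:mass}(e),
\begin{equation}
\label{eq:narrow}
x(u)<N\quad\mbox{if $u$ is not wide.}
\end{equation}

\begin{lemma}
\label{le:stable}
If $U$ is heavy and every heavy node inside $U$ contains $i$, then $v$ and $v^i$ have the same groups.
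\end{lemma}
\proof
Nodes not containing $i$ have the same status in both vectors, and $U$ and its ancestors are heavy in both. So the cores outside $U$ are the same. In both vectors the heavy nodes inside $U$ contain $i$, so $U$ contains exactly one core.
\QED

\subsection{The sale}
Let $U$ again be a node of small bidders, and let $X$ be a set of at most $4t$ goods that may not be sold. Call $i\in U$ {\em eligible} if
\begin{enumerate}
\item[(E1)] every heavy node inside $U$ contains $i$, and
\item[(E2)] some node $z$ with $i\in z\subseteq U$ has $2t\le x(z\cap[1,i))\le P(z)+\Gamma$.
\end{enumerate}

If $b$ exists, we first hold a rehearsal. Its {\em marks} are the following bidders: $e(b)$; the last bidder of each block found in the searches for $b$ at all depths, successful or not; and, for each node $z\subsetneq U$, the first bidder $y$, if any, with $x(z\cap[1,y])\ge P(z)-2\Delta$.

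At the start, $X$ and the goods of $b$ are {\em reserved}. The bidders of $R(b)$ are visited in order. Bidder $i$ has a {\em turn} if the bidders strictly between the last mark before $i$ and $i$ have reserved fewer than $t$ goods. At his turn he picks from the unreserved goods, and his pick is reserved.

\begin{definition}[The sale $(U,X)$]
An eligible bidder $i$ is offered the following, at the price $p$ per good.
\begin{enumerate}
\item[(O1)] If a tight list assigns him a bundle disjoint from $X$, and all its other bundles are profitable for their bidders, he is offered that bundle.
\item[(O2)] If he has a turn and $b$ fits $R(b)\setminus\{i\}$, he is offered every bundle of goods that were unreserved at his turn.
\end{enumerate}
Nothing else is offered. Each bidder receives his pick from his offer.
\end{definition}

By Lemma~\ref{le:rigid}, (O1) and (O2) never apply to the same bidder. The offer to $i$ does not depend on $v_i$. Indeed, eligibility and (O1) refer only to other bidders. Whether $e(b)<i$ is determined by the bidders before $i$, and in that case so are $b$, the marks before $i$ and the rehearsal up to $i$. We may therefore speak of the offer to $i$ also when he is the only large bidder in $U$: it is the offer he would get by declaring zero.

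\begin{theorem}
\label{the:sale}
Let $U$ be a node of small bidders. The bundles sold in the sale $(U,X)$ are disjoint and avoid $X$. If anything is sold, $U$ is heavy. If $U$ is a group, the welfare is at least $\theta$.
\end{theorem}
\proof
Bundles sold under (O1) come from the unique tight list, and bundles sold under (O2) are picks of the rehearsal. If both kinds occur, the tight list is $b$ by Lemma~\ref{le:rigid}, and its goods were reserved from the start. This proves the first claim. A purchase under (O1) shows that the tight list is approved, and a purchase under (O2) shows that $b$ fits $R(b)$. This proves the second.

Let $U$ be a group. Suppose first that it is its own core and has an approved tight list. By~(\ref{eq:prefix}) the bidders named are eligible, with $z=U$. At least $t$ of their $5t$ bundles avoid $X$, and each is worth more than $p$. The welfare exceeds $tp=\theta$.

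In the remaining cases we find an interval $J\subseteq R(b)$ that begins right after a mark and has mass at least $\Delta$, such that each $i\in J$ is eligible and $b$ fits $R(b)\setminus\{i\}$.
\begin{itemize}
\item Suppose $U$ is its own core and has no approved tight list. Then $b$ fits $R(b)$ at some depth but is not tight. Take the first gap of mass at least $\Delta$, and let $J$ be its shortest prefix of mass at least $\Delta$. Removing a bidder of $J$ leaves the blocks intact. The bidders of $U$ before him have mass at least $P(U)$ and at most
\[
P(U)+2\Delta+\ell(10h\Delta+1+\Delta)+\Delta\le P(U)+\Gamma ,
\]
so he is eligible.
\item Suppose the core is $z\subsetneq U$. Then $x(U)\ge x(z)\ge P(z)\ge P(U)+2\Gamma$, so Lemma~\ref{le:heavy}(b) gives the required fit. By~(\ref{eq:prefix}) the mark of $z$ comes after $e(b)$. The bidders of $z$ after that mark have mass greater than $2\Delta-1$. Let $J$ be their shortest prefix of mass at least $\Delta$. Its bidders lie in the core, which gives (E1), and the node $z$ gives (E2).
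\end{itemize}
Every bidder of $J$ who has a turn therefore receives his pick from the rehearsal. It suffices to show that these picks contain at least $t$ goods.

A node $z\subsetneq U$ that contributes a mark has a heavy parent, by Lemma~\ref{le:heavy}(b). A group contains at most $h$ heavy nodes, so there are at most $1+h\ell+2h\le2h\ell$ marks. Fewer than $2t$ goods are reserved from one mark to the next, and after the last. In all, at most $4t+5t^2+4th\ell$ goods are reserved.

Suppose the bidders of $J$ picked fewer than $t$ goods. Then all of them had turns, and fewer than $t$ picked something. Every profitable bundle of the others meets the reserved goods. By Lemma~\ref{le:mass}(a,b), $x(J)<5t+5t^2+4th\ell\le\Delta$, a contradiction.
\QED

\section{A truthful market at a fixed scale}
\label{sec:market}
We turn to Example~\ref{ex:barely}. Fix a node $u$. In this section only its bidders take part. If $u$ is wide, let $U_0,\ldots,U_{2q+1}$ be its first $K$ groups from the left. Every notion below that mentions these groups presupposes that $u$ is wide.

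We hold a sale in $U_0$, and also offer its bidders the lot $G$ at the price $\theta$. If a large bidder there prefers his pick to the lot, he keeps the pick and the sale moves to a later group. Each move has two possible destinations, and so reveals one bit.

\subsection{Plans}
Let $a$ be the only large bidder of a group $U$, and let $S$ be his pick from his offer in the sale $(U,X)$. He is {\em content} with $X$ if he is not huge and $v_a(S)-p|S|\ge V_a-\theta$. In that case $0<|S|<2t$, and he is eligible.

A {\em plan} consists of a bidder $a_0$, a bundle $S_0$ with $0<|S_0|<2t$, a set $B$ of at most $t$ other bidders called {\em voters}, and disjoint non-empty bundles $A_j$ for $j\in B$ whose union $T$ has fewer than $2t$ goods. A plan is given by two sets of fewer than $2t$ bidder--good pairs, so we may write it with $q=4th$ bits $\gamma_1,\ldots,\gamma_q$.

If $a_0\in U_0$ is content with $\emptyset$, he has a {\em greedy plan}. Its bundle $S_0$ is his pick. Take the smallest node $z$ satisfying (E2) for $a_0$. Let the bidders of $z\cap[1,a_0)$ pick in order from the goods that none of them has yet picked, until they hold at least $t$ goods. This point is reached, for otherwise their mass would be less than $2t$. Those who pick something are the voters, and their picks are the $A_j$. Note that $\sum_{j\in B}v_j(A_j)>\theta$.

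A sequence $a_0,\ldots,a_r$ of large bidders, with $r\le q$, {\em follows} a plan if $a_0$ is the bidder of the plan, $a_0\in U_0$, and $a_c$ is the only large bidder of $U_{2c-1+\gamma_c}$ for $1\le c\le r$. We then put $X_0=\emptyset$ and $X_c=T\cup S_{c-1}$, where $S_c$ for $c\ge1$ is the pick of $a_c$ in the sale of his group with the set $X_c$. We use $X_c$ only when the earlier members are not huge, so $|X_c|<4t$. To say that $a_c$ is content means that he is content with $X_c$.

\begin{definition}
A single large bidder $a_0\in U_0$ forms a {\em regular} sequence, with $X_0=\emptyset$. For $1\le r\le q$, the sequence $a_0,\ldots,a_r$ is {\em regular} if $a_0$ is content, the sequence follows his greedy plan, and $a_1,\ldots,a_{r-1}$ are content.
\end{definition}

Regularity does not depend on the type of the last member, as long as he is large. It does depend on the voters, so they need a different test.

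\begin{definition}
A plan is {\em announced} if the following hold.
\begin{enumerate}
\item[(A1)] $B\subseteq U_0$, $x(U_0\setminus B)\ge P(U_0)$, and every heavy node inside $U_0$ contains $a_0$. Every node $z\subseteq U_0$ that meets $B$ but does not contain $a_0$ has $x(z\setminus B)+t<P(z)$.
\item[(A2)] No bidder outside $B$ is huge. The large bidders outside $B$ are either a sequence $a_0,\ldots,a_q$ that follows the plan (a {\em short} announcement), or such a sequence and one more bidder $a_{q+1}\in U_{2q+1}$ (a {\em long} announcement). In the latter case we put $X_{q+1}=T$.
\end{enumerate}
A plan is {\em supported} if it is announced and either some voter is large or $\sum_{j\in B}v_j(A_j)>\theta$.
\end{definition}

\begin{lemma}
\label{le:plan}
At most one plan is announced. Whatever its voters declare, it stays announced, with the same groups and the same offers to $a_1,a_2,\ldots$. If the large bidders form a regular sequence $a_0,\ldots,a_q$ and $a_q$ is not huge, then the greedy plan is supported.
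\end{lemma}
\proof
The groups $U_1,\ldots,U_{2q}$ contain no voters, so their large bidders determine the bits of an announced plan.

Let the voters change their declarations. Nodes disjoint from $B$ are unaffected. The node $U_0$ contains the large bidder $a_0$, so by (A1) it stays heavy, and so do its ancestors. By (A1) and Lemma~\ref{le:heavy}(a), every heavy node inside $U_0$ still contains $a_0$. Thus $U_0$ still has exactly one core, and the groups are unchanged. The other conditions and the offers do not involve the voters.

For the last claim only (A1) needs proof. Since $a_0$ has a non-empty offer, he satisfies (E1), and $x(U_0\cap[1,a_0))\ge P(U_0)+t$. Let $z$ be the node used to form the greedy plan. A node $z'$ that meets $B$ but does not contain $a_0$ lies inside $z\cap[1,a_0)$. Therefore $x(z')+t\le P(z)+\Gamma+t<P(z')$.
\QED

\subsection{Allocation and payments}
Round each positive $V_j$ up to a power of two. The {\em leader} is the last bidder of $u$ with the highest rounded value. There is a number $\pi_i\ge0$, depending only on the other bidders, such that $i$ is the leader exactly when $V_i>\pi_i$.

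\begin{definition}[The market $(u,\theta)$]
Each bidder $i\in u$ has one of four roles, {\em determined in the vector $v^i$}.
\begin{itemize}
\item He is a {\em voter} if he is a voter of the announced plan.
\item He is a {\em guest} if he is the last large bidder, say $a_r$, and either
\begin{enumerate}
\item[(G1)] the large bidders form a regular sequence, or
\item[(G2)] a plan is supported, its announcement is long, its voters are small, and $a_0,\ldots,a_q$ is not regular.
\end{enumerate}
\item He is the {\em substitute} if a plan is supported, its announcement is long, its voters are small, $a_0,\ldots,a_q$ is regular, $a_{q+1}$ is not content, and $i=a_q$.
\item Otherwise he is an {\em outsider}.
\end{itemize}
A guest $a_r$ may buy from his offer in the sale of his group with the set $X_r$, or he may buy $G$ for $\theta$. The substitute may buy $G$ for $\theta$. An outsider may buy $G$ for $\max(\pi_i,\theta)$ if, in $v^i$, $u$ is wide and no plan is supported, and for $\max(\pi_i,2\theta)$ otherwise. Each of these bidders receives $G$ if it is strictly better for him than his other options, including buying nothing. Failing that, a guest receives his pick and the others receive nothing.

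The voters receive an outcome of highest score among the following, and make Clarke's payments: nothing, with score $\theta$; the bundles $A_j$, with score $\sum_{j\in B}v_j(A_j)$; or $G$ for one voter $j$, with score $V_j$. The second outcome is available only if the last bidder of the announcement is content. Ties are broken in the order listed, and then by index.
\end{definition}

Rule (G2) and the substitute are there because the voters cannot tell whether the sequence is regular. They must stand aside whenever its last bidder {\em might} buy the lot, and somebody else must be served if he does not.

Call a node {\em live} if it is wide or contains a huge bidder.

\begin{theorem}
\label{the:market}
The market $(u,\theta)$ allocates disjoint bundles and is truthful. Moreover:
\begin{enumerate}
\item[(a)] If $i$ receives goods, then $u$ is live, and $v$ and $v^i$ have the same wide nodes. If $i$ is also small, then $u$ is wide.
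\item[(b)] If $u$ is live, the welfare is at least $\max(\theta,V(u))/2$.
\end{enumerate}
\end{theorem}
\proof
No bidder affects his role, and a bidder who is not a voter receives his best entry from a menu he does not affect. By Lemma~\ref{le:plan}, the voters are exactly those of the plan announced in $v$, if there is one, and they do not affect their set of outcomes. This gives truthfulness.

We prove (a). If $i$ is large, $v$ and $v^i$ have the same heavy nodes. If $u$ is not wide, he is an outsider whose price is at least $2\theta$, so he is huge. If $i$ is small, he is a voter or a guest with a non-empty pick. In both cases $u$ is wide in $v^i$, so it suffices to show that $v$ and $v^i$ have the same groups. For a voter this is Lemma~\ref{le:plan}. For a guest, his group in $v^i$ is heavy in $v$ by Theorem~\ref{the:sale}, and (E1) lets us apply Lemma~\ref{le:stable}.

Conversely, by Lemma~\ref{le:stable}, a bidder $i$ who has a non-empty pick in a sale in a group of $v$ has the same groups in $v^i$. So we may use the groups of $v$ to determine the roles of all possible buyers. For disjointness and (b) we distinguish three cases. They are exhaustive, because a plan announced in the presence of a huge bidder has him as a voter and is supported.

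{\em Case 1: some bidder is huge and no plan is announced.} The leader $g$ is huge. There are no voters. No other bidder is a guest or the substitute, since those roles require that nobody else be huge. So only $g$ can buy, and his price for $G$ is less than $V_g$. If he buys $G$, the welfare is $V_g\ge V(u)/2$. Otherwise he is a guest and the only huge bidder, and his pick is worth at least $V_g-\theta\ge V(u)/2$.

{\em Case 2: no bidder is huge and no plan is supported.} Voters, if there are any, are small and receive nothing. If $u$ is not wide, nothing is sold, by (a). Let $u$ be wide. As $V(u)\le2\theta$, welfare $\theta$ suffices. If there is no large bidder, the outcome is that of the sale $(U_0,\emptyset)$, and Theorem~\ref{the:sale} applies.

Otherwise let the large bidders be $a_0<\cdots<a_r$. The last is the leader, and the others are outsiders who do not buy. No buyer is a guest by (G2), since a plan would then be supported in $v$.

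Suppose the sequence is regular and $a_r$ is content. Then $r<q$ by Lemma~\ref{le:plan}. The guest $a_r$ receives $S_r$. The small buyers are those of the sale in the next group prescribed by the greedy plan, with the set $T\cup S_r$. Theorem~\ref{the:sale} gives disjointness and welfare $\theta$.

If the sequence is not regular, or $a_r$ is not content, no small bidder buys. Then $a_r$, as an outsider or as a guest respectively, buys $G$, which is worth more than $\theta$ to him.

{\em Case 3: a plan is supported.} A large outsider sees the same supported plan, is not huge, and does not buy. A small bidder who is not a voter can buy only through (G2). This requires that, in $v$, the announcement be short, the voters small, and $a_0,\ldots,a_q$ not regular.

If some voter is large, only the voters receive goods. Their welfare is at least $V(B)>\theta$, while all other bidders have $V_i\le2\theta$. This proves (b).

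Let all voters be small, and let $a$ be the last bidder of the announcement. If $a$ is content, the voters receive the bundles $A_j$, which are worth more than $\theta$. Otherwise they receive nothing. The remaining purchases are as follows.
\begin{itemize}
\item {\em Short and regular, or long and not regular.} The bidder $a$ is a guest. If he is content he receives his pick, which avoids $T$. Otherwise he buys $G$.
\item {\em Short and not regular.} No large bidder buys. The sale $(U_{2q+1},T)$ takes place. It avoids $T$ and has welfare at least $\theta$.
\item {\em Long and regular.} If $a$ is content, nobody else buys. Otherwise the substitute $a_q$ buys $G$.
\end{itemize}
Here ``regular'' refers to $a_0,\ldots,a_q$. In each event the bundles are disjoint and the welfare is at least $\theta$.
\QED

\section{A truthful mechanism for general bidders}
\label{sec:main}
It remains to choose $u$ and $\theta$. We let sibling nodes compete, and give the winner the critical scale at which it would still have won. This applies to scales the critical-value principle that~\cite{LOS} applies to payments.

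We first add a scale $0$. At this scale every bidder with $V_i>0$ is large and huge, mass counts those bidders, and $z$ is heavy if $x(z)\ge P(z)$. In $v^i$, bidder $i$ values $G$ at $1$. The market $(u,0)$ is a second-price auction of $G$ among the bidders of $u$, with no sale if all their values are zero. Theorem~\ref{the:market} is immediate at this scale. Lemma~\ref{le:heavy}(d) extends to it, because $x_0\ge x_\theta$.

A live node stays live at all smaller scales, and its ancestors are live. If $V(z)>0$, the node $z$ is live when $\theta<V(z)/2$. It is not live when $\theta\ge tV(z)$, since its mass is then zero. Its {\em capacity} $c(z)$ is the largest scale at which it is live. If $V(z)=0$ we put $c(z)=0$.

Of two siblings, the {\em winner} is the one of higher capacity, or the left one in a tie. For a node $z$ with sibling $z'$, put $\kappa(z)=c(z')$ if $z$ is the left one, and $\kappa(z)=2c(z')$ otherwise. This number does not depend on the bidders of $z$. If $V(z)>0$, then $z$ is the winner exactly when it is live at scale $\kappa(z)$.

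\begin{definition}[Descent Mechanism]
Start with $u=\{1,\ldots,n\}$ and $\theta=0$. As long as some child of $u$ is wide at scale $\theta$, let $z$ be the winning child and replace $(u,\theta)$ by $(z,\max(\theta,\kappa(z)))$. Then run the market $(u,\theta)$. Bidders outside $u$ receive nothing and pay nothing.
\end{definition}

\begin{lemma}
\label{le:truth}
The descent mechanism is truthful.
\end{lemma}
\proof
Fix a bidder $i$, and define his {\em own descent} as follows. Start at the root with scale $0$. At $(u,\theta)$, test whether some child of $u$ is wide at scale $\theta$ in the vector $v^i$ of that scale. If so, move to $(z,\max(\theta,\kappa(z)))$, where $z$ is the child containing $i$. This descent, and the market at its end, do not depend on $v_i$.

We claim that if $i$ receives goods in the market $(u^*,\theta^*)$ at the end of either descent, the two descents coincide. Consider a step of that descent, from $(u,\theta)$ to a child $z\supseteq u^*$. We have $\theta\le\theta^*$ and $\kappa(z)\le\theta^*$.

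If $i$ is large at scale $\theta^*$, he is large at scale $\theta$, and the tests of the two descents agree. If he is small at scale $\theta^*$, then $u^*$ is wide at that scale by Theorem~\ref{the:market}(a). So $z$ is wide at scale $\theta$, in $v$ and in $v^i$, and the tests again agree. In both cases $u^*$ is live at scale $\theta^*$, so $z$ is live at scale $\kappa(z)$ and is the winner. Both descents therefore take this step. At $(u^*,\theta^*)$ the tests agree by Theorem~\ref{the:market}(a), so both stop. This proves the claim.

In every market, a bidder who receives no goods pays nothing. Hence, whatever $i$ declares, his bundle and payment are those he has in the market at the end of his own descent. That market is truthful.
\QED

\begin{lemma}
\label{le:ratio}
The ratio of the descent mechanism is at most $4k/t+8hN$.
\end{lemma}
\proof
Assume that some value is positive. The root is live at scale $0$. At each step the winner has positive capacity, at least $\theta$ and at least $\kappa(z)$. So the final node $u$ is live at the final scale $\theta$. Put $M=\max(\theta,V(u))$. By Theorem~\ref{the:market}(b) the welfare is at least $M/2$.

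The bidders are partitioned into $u$ and fewer than $h$ losing siblings. No child of $u$ is wide, so $x_\theta(u)\le2N$ by~(\ref{eq:narrow}). If $\theta=0$, all bidders outside $u$ have value zero, and the optimum is at most $2NM$.

If $\theta>0$, each losing sibling $z$ has capacity at most $\theta$, so it is not live at scale $2\theta$. Thus $V(z)\le4\theta$ and $x_{2\theta}(z)<N$. Apply Lemma~\ref{le:mass}(c) to an optimal allocation, at scale $\theta$ in $u$ and at scale $2\theta$ in each losing sibling. The optimum is at most
\[
\frac{2\theta}{t}\,k+4(h-1)N\theta+2NM\le\left(\frac{2k}{t}+4hN\right)M .
\]
\QED

We can now prove our main result.

\begin{theorem}
\label{the:main}
For $n$ bidders with arbitrary monotone types and $k\ge2$ goods, there is a deterministic truthful mechanism of ratio $O(k^{6/7}\log^{9/7}(nk))$. Its payments are non-negative, and no truthful bidder has negative utility. For rational values, given value and demand queries, it runs in time polynomial in $n$, $k$ and the bit length of the values. In particular, it runs in polynomial time on lists of exclusive bids.
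\end{theorem}
\proof
If $k<h^9$, sell $G$ in a second-price auction. The ratio is at most $k\le k^{6/7}h^{9/7}$. Otherwise run the descent mechanism with $t=\lceil(k/h^9)^{1/7}\rceil$. It is truthful by Lemma~\ref{le:truth}. We have $\Gamma=O(t^5h^5)$ and $N=O(t^6h^8)$, so Lemma~\ref{le:ratio} gives the ratio
\[
O(k/t+t^6h^9)=O(k^{6/7}h^{9/7}).
\]
Every payment is either Clarke's payment or a non-negative price that the bidder may refuse. The running time is established in the next section.
\QED

\section{Complexity considerations}
\label{sec:complexity}
\begin{proposition}
The descent mechanism, including its payments, can be computed in polynomial time with value and demand queries.
\end{proposition}
\proof
A mass is computed from a linear program with at most $n+k$ constraints. Its dual has a variable $\alpha_i\ge0$ for each bidder, a variable $\rho_g\ge0$ for each good, and the constraints $\alpha_i\ge v_i(S)-\sum_{g\in S}(p+\rho_g)$. Demand queries at the prices $p+\rho_g$ separate these constraints, so the ellipsoid method finds the value in polynomial time, as in~\cite{NS,BN}. A pick from a set of goods is a demand query with prohibitive prices on the other goods.

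Greedy lists and plans, fits, marks, eligibility and rehearsals each need polynomially many masses and picks. To find a tight list $w$, try every value of $e(w)$ and every depth $j$. By~(\ref{eq:read}), its nodes $C_r$ are exactly the nodes $C$ of depth $j$ with $x(C\cap R(w))\ge5\Delta$, and these masses determine the bits $\beta_r(w)$. This leaves one candidate, which we test. The only candidate for an announced plan is read from the groups, and is tested in the same way.

There are fewer than $2n$ nodes, each capacity lies among $O(\log(2t))$ scales, and the descent has fewer than $h$ steps. The final market needs one evaluation of $v^i$ for each bidder, and the voters have at most $t+2$ outcomes.
\QED

If only queries are counted, the dependence of the ratio on $n$ can be removed. Qiu and Weinberg~\cite{QW} give, for $\log k\le\lambda\le k$, a deterministic truthful mechanism of ratio $O(k/\lambda)$ that asks each bidder $2^{O(\lambda)}$ value queries.

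\begin{proposition}
For every number of bidders, there is a deterministic truthful mechanism of ratio $O(k^{15/16})$ that makes polynomially many value and demand queries.
\end{proposition}
\proof
If $h\le k^{1/16}$, use Theorem~\ref{the:main}, since $6/7+9/112=15/16$. Otherwise use the mechanism of~\cite{QW} with $\lambda=\min(h,k)$, for which $2^{O(\lambda)}$ is polynomial in $nk$.
\QED

\section{Conclusion and future work}
\label{sec:conclusion}
A deterministic truthful auction can beat the sale of the whole lot by a power of the number of goods without assuming that bidders are single-minded. To do so it must leave the maximal-in-range family. Ours uses Clarke's payments only over a few outcomes, which are named by bidders other than those who vote on them.

The best exponent now lies between $1/2$ and $6/7$, and we do not know whether $1/2$ can be reached. Our loss comes from the mass $N$ needed to announce lists and plans, so shorter descriptions would improve the ratio directly. It would also be of interest to know whether such announcements improve the deterministic ratio $O(\sqrt{k/\log k})$ known for subadditive bidders~\cite{QW}.

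\end{document}
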